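\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{comm}[theorem]{Comment}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\As}{\mathscr{A}}
\newcommand{\Ms}{\mathscr{M}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\tW}{\tilde W}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} \emph{#2}.}

\begin{document}

\title[Classification of blowup rates for the 2D Keller-Segel system]{Classification of blowup rates for the 2D Keller-Segel system without sign or symmetry assumptions}
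\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time blowup for the two dimensional parabolic-elliptic Keller-Segel system with an arbitrary real valued datum in $L^1$. Collot, Ghoul, Masmoudi and Nguyen constructed solutions that concentrate one stationary state at a scale $\lambda$, with a stable law and, for sign-changing radial data, with the unstable laws $\lambda\sim C(T-t)^{\ell/2}|\ln(T-t)|^{-\ell/(2(\ell-1))}$, $\ell\geq2$. We prove a converse. Every blowup solution decomposes, continuously in time, into finitely many concentrated stationary states and a fixed integrable function. When there is one stationary state, its scale obeys one of these laws or vanishes faster than every power of $T-t$. No sign, symmetry or smallness is assumed. For radial solutions we exclude the last possibility, and the classification is complete.
\end{abstract}

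\maketitle

\section{Introduction}

\subsection{The Keller-Segel system}

The parabolic-elliptic version of the Keller-Segel model of chemotaxis \cite{KS} is
\begin{equation}\label{KS}
\pa_tu=\Delta u-\nabla\cdot(u\nabla\Phi_u),\qquad \nabla\Phi_u=-\frac1{2\pi}\frac{x}{|x|^2}*u,\qquad x\in\Rb^2 .
\end{equation}
Each real valued $u_0\in L^1(\Rb^2)$ generates a unique maximal mild solution on an interval $[0,T)$. It lies in $W^{k,1}\cap W^{k,\infty}$ for all $k$ at positive times, and $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$ if $T<\infty$; see \cite{Wei,BC2}. The mass $\int u$ is conserved, and it is invariant under the scaling $u\mapsto\lambda^{-2}u(x/\lambda,t/\lambda^2)$. The stationary states
\[
U_{\lambda,z}(x)=\frac1{\lambda^2}U\Big(\frac{x-z}\lambda\Big),\qquad U(x)=\frac8{(1+|x|^2)^2},
\]
have mass $8\pi$. A nonnegative solution blows up in finite time exactly when its mass exceeds $8\pi$ \cite{BDP,Wei}. The dynamics at mass $8\pi$ with finite second moment was determined by Buseghin-Collot \cite{BC1}.

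The known singularities form by concentration of stationary states. Herrero-Vel\'azquez \cite{HV} gave the first example and Rapha\"el-Schweyer \cite{RS} proved radial stability. Collot-Ghoul-Masmoudi-Nguyen \cite{CGMN} obtained stability under nonradial perturbations of either sign, with the sharp law
\begin{equation}\label{law1}
\lambda(t)\sim 2e^{-\frac{2+\gamma}2}\sqrt{T-t}\;e^{-\sqrt{\frac{|\ln(T-t)|}2}},
\end{equation}
where $\gamma$ is the Euler constant. For each integer $\ell\geq2$ they also found radial sign-changing solutions with
\begin{equation}\label{lawl}
\lambda(t)\sim C\,(T-t)^{\frac\ell2}\,|\ln(T-t)|^{-\frac\ell{2(\ell-1)}},\qquad C>0 .
\end{equation}
Blowup at several points was constructed in \cite{BDPM}, and a collision of two stationary states in \cite{CGMN2}.

The problem of classifying the singularities was posed by Vel\'azquez \cite{Vel}, and the classification of the rates in the nonradial case is singled out in \cite[Comment 1.5]{CGMN}. For radial nonnegative solutions, Mizoguchi \cite{Miz} proved that \eqref{law1} is the only law; see also \cite{BC2}. For nonnegative solutions without symmetry, Suzuki \cite{Suz} and Chen-Li-Wang \cite{CLW} showed that the concentrated mass is a multiple of $8\pi$, and described the limits at the scale $\sqrt{T-t}$. These results do not reach the laws \eqref{lawl}, which need a change of sign. The discussion in \cite[Section 1.2]{CGMN2} leaves open which mechanisms exist for sign-changing nonradial solutions.

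\subsection{Statement of the result}

We first identify the shape of an arbitrary singularity.

\begin{theorem}[Soliton resolution]\label{th1}
Let $u_0\in L^1(\Rb^2)$ be real valued, with $T<\infty$. There are an integer $N\geq1$, a function $u^*\in L^1(\Rb^2)$, scales $\lambda_j(t)$ and points $x_j(t)$ such that
\[
\Big\|u(t)-\sum_{j=1}^NU_{\lambda_j(t),x_j(t)}-u^*\Big\|_{L^1(\Rb^2)}\to0\qquad\text{as }t\to T .
\]
Moreover each $x_j(t)$ converges, $\lambda_j=o(\sqrt{T-t})$, and $|x_i-x_j|\gtrsim\sqrt{T-t}$ for $i\neq j$. One has $N=1$ if $u_0$ is radial or if $\int u_0^+<16\pi$.
\end{theorem}

Our main result concerns the speed of concentration.

\begin{theorem}[Classification of the blowup rates]\label{th2}
Assume that $N=1$ in Theorem \ref{th1}, and write $\lambda=\lambda_1$. Exactly one of the following holds.
\begin{itemize}
\item[(i)] \emph{(Stable law)} $\lambda$ satisfies \eqref{law1}.
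\item[(ii)] \emph{(Unstable laws)} $\lambda$ satisfies \eqref{lawl} for some integer $\ell\geq2$ and some $C>0$.
\item[(iii)] \emph{(Infinite order)} $\lambda(t)=O((T-t)^n)$ for every $n$.
\end{itemize}
If $u_0$ is radial, then \emph{(iii)} does not occur. If $u_0\geq0$, then \emph{(i)} holds.
\end{theorem}

\begin{remark}
Thus the laws of \cite{CGMN} are exactly the blowup laws of radial solutions of \eqref{KS}. Without symmetry, they are exactly the laws of finite order at which one stationary state can collapse. We have not been able to decide whether (iii) occurs for some datum that is both nonradial and sign-changing. We do not address the rates when $N\geq2$.
\end{remark}

\begin{comm}[Why no other exponent appears]
Around a point mass $8\pi$ the density is governed by $\Delta+\frac4r\pa_r$, whose nonradial modes $r^{\sqrt{4+k^2}-2}\cos k\theta$ have irrational exponents. Their quadratic interaction forces the radial part. When $\ell\geq4$ this forcing is in general larger than the whole radial dynamics that produces \eqref{lawl}. So the nonradial part cannot be treated as an error, and one could expect new rates. We show that the forcing, although rough in space, has a Taylor expansion in $T-t$ almost to the order at which $\lambda^2$ vanishes. It can then be removed by a corrector that vanishes at the center of the stationary state.
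\end{comm}

\begin{comm}[Earlier ideas used]
Lemma \ref{lem:reg} rests on the monotonicity formula of Wei \cite{Wei}. The test function in Lemma \ref{lem:vir} is that of Biler-Karch-Zienkiewicz \cite{BKZ}. Lemma \ref{lem:quant} adapts the scheme of \cite{Suz,CLW}. Estimates by rescaling and three-annulus arguments are due to Simon \cite{Sim1,Sim2}, and pointwise Taylor classes to Calder\'on-Zygmund \cite{CZ}. Intersection numbers were used to classify type II rates in \cite{Miz07,Miz}. From \cite{RS,CGMN} we use the coercivity of the linearized free energy.
\end{comm}

\noindent\textbf{Notations.} We write $A\lesssim B$ if $A\leq CB$, where $C$ may depend on the solution and on fixed exponents, and $A\sim B$ if $A/B\to1$. We set
\[
\sigma=T-t,\qquad\tau=-\ln\sigma,\qquad\As=\Delta+\frac4r\pa_r ,
\]
where $\Delta$ is the Laplacian of $\Rb^2$. The cut-off $\chi$ is smooth, radial and nonincreasing, equal to $1$ on $B_1$ and supported in $B_2$. The angular average of $g$ is $g^0$, and $g^\perp=g-g^0$. The Laguerre polynomials $L_j$ are normalized by $L_j(0)=1$, so that $\int_0^\infty L_j^2e^{-s}ds=1$.

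\subsection{Strategy of the proof}

\noindent\underline{\textit{The profile.}} The negative part of $u$ is bounded, so all blowup limits are nonnegative. A sharp localized virial inequality bounds the mass around a concentration point by $8\pi$ up to a small error. This gives a uniform tail estimate. The free energy, which is not defined for $u$, is then finite on the blowup limits and shows that they are stationary.

\smallskip
\noindent\underline{\textit{Reduction to a radial equation.}} When $N=1$, the nonradial part of $u$ is almost bounded. The integrated partial mass $Q$ solves $\pa_tQ=\Delta Q-(\pa_rQ)^2/(2r^2)+\Sigma$, with $\Sigma$ quadratic in the nonradial part.

\smallskip
\noindent\underline{\textit{The blowup laws.}} If $\Sigma$ can be neglected, the rescalings of $Q$ converge to a homogeneous caloric polynomial, whose degree is $\ell$. An explicit barrier relates its amplitude to $\lambda^2$, and two weighted averages of $Q$ give \eqref{law1} or \eqref{lawl}. The other possibility is that $\lambda$ vanishes to the order at which $\Sigma$ matters.

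\smallskip
\noindent\underline{\textit{Regularity in time.}} In that case the solution has a Taylor expansion in time to almost the same order. We subtract from $Q$ a polynomial in time and start again with a smaller source. Each round gains half a power of $T-t$.

\smallskip
Theorem \ref{th1} is proved in Section \ref{sec2}. Section \ref{sec3} derives the trichotomy of Theorem \ref{th2} from two propositions, which are proved in Sections \ref{sec4} and \ref{sec5}. Section \ref{sec6} treats radial and nonnegative data. Three linear estimates are placed in the Appendix.

\section{Soliton resolution}\label{sec2}

\subsection{Two local estimates}

We move the origin of time so that $u$ is smooth and bounded at $t=0$. By Kato's inequality $\int u^+$ and $\int u^-$ do not increase. Since $\pa_tu-\Delta u+\nabla\Phi_u\cdot\nabla u=u^2\geq0$, the infimum of $u$ does not decrease. Hence
\begin{equation}\label{M}
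\|u(t)\|_{L^1}\leq M,\qquad u\geq-M\qquad\text{on }[0,T).
\end{equation}
So $u^-$ has mass $O(r^2)$ in a ball of radius $r$, and limits of rescalings of $u$ at vanishing scales are nonnegative. Symmetrization gives
\begin{equation}\label{weak}
\frac d{dt}\int u\varphi=\int u\Delta\varphi-\frac1{4\pi}\iint K_\varphi\,u(x)u(y),\qquad K_\varphi=\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2},
\end{equation}
and therefore
\begin{equation}\label{equi}
\Big|\frac d{dt}\int u\varphi\Big|\lesssim\|\nabla^2\varphi\|_{L^\infty}.
\end{equation}

\begin{lemma}[Regularity below $8\pi$]\label{lem:reg}
Let $\e>0$, let $r$ be small in terms of $\e$, and let $t\geq T/2$. If $\int_{B_r(x)}|u(t)|\leq8\pi-\e$, then $|\nabla^ku(x,t)|\leq C_{\e,k}r^{-2-k}$ for all $k$.
\end{lemma}

\begin{proof}
By \eqref{M} and \eqref{equi}, the mass of $|u|$ in $B_{r/2}(x)$ is at most $8\pi-\e/2$ on an interval $[t-cr^2,t]$. By parabolic regularity it suffices to bound $r^2|u|$ on a smaller cylinder. If there is no such bound, the doubling lemma of \cite{PQS} and a rescaling produce a nonzero bounded solution $V\geq0$ of \eqref{KS} on $\Rb^2\times(-\infty,0]$, with mass $m<8\pi$. The distant mass leaves no trace in the limit, since the mass beyond distance $\rho$ creates a field $O(M/\rho)$. Let $s=1-t$ and $\varphi=e^{-|x|^2/4s}$. Then $\pa_t\varphi+\Delta\varphi=-\varphi/s$ and
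\[
-4sK_\varphi=\varphi(x)+\varphi(y)+\frac{(\varphi(x)-\varphi(y))(|x|^2-|y|^2)}{|x-y|^2}\leq\varphi(x)+\varphi(y).
\]
So $\frac d{dt}\int V\varphi\leq-\frac1s(1-\frac m{8\pi})\int V\varphi$. Integration from $t=-\infty$ gives $V=0$, a contradiction.
\end{proof}

Where the lemma applies, $u$ solves a linear equation with coefficients that are bounded and smooth in space at the scale $r$. Its derivatives are then also controlled by local space-time $L^1$ norms.

Let $\psi(x)=(1-|x|^2)_+^2$ and $G(z,r,t)=\int u(x,t)\psi(\frac{x-z}r)dx$. At a point where $\nabla_zG=0$, put
\[
m=\int_{B_r(z)}u,\qquad q=\int_{B_r(z)}|u|\frac{|x-z|^2}{r^2},\qquad e=\int_{|x-z|>r}|u|\frac{r^2}{|x-z|^2}.
\]
We claim that
\begin{gather}
q-Cr^2\leq m-G\leq2q,\qquad r|\pa_rG|\leq4q,\qquad r^2|\pa_tG|\lesssim|m-8\pi|+q,\label{G1}\\
r^2\pa_tG\geq\tfrac1\pi(m-8\pi)(m-2q)-C(q^2+qe+r^2).\label{G2}
\end{gather}
The first two estimates are immediate. For the others, rescale $B_r(z)$ to $B_1$ and use \eqref{weak}. For $x,y\in B_1$,
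\[
\Delta\psi=-8+16|x|^2,\qquad-4\leq K_\psi(x,y)\leq-4+4(|x|^2+|y|^2+x\cdot y).
\]
The condition $\int u\nabla\psi=0$ gives $|\int_{B_1}ux|\leq q$. This accounts for all terms except $qe$; the negative part of $u$ costs $O(r^2)$ in \eqref{G2}. For $|x|<1<|y|$, the same condition allows us to replace $\frac{x-y}{|x-y|^2}$ by $\frac{x-y}{|x-y|^2}+\frac y{|y|^2}$, whose length is $\frac{|x|}{|y||x-y|}$. As $|\nabla\psi(x)|\leq8|x|(1-|x|)$ and $|x-y|\geq|y|(1-|x|)$, these pairs contribute $O(qe)$.

\begin{lemma}[Localized virial bound]\label{lem:vir}
There is $\e_0=\e_0(M)>0$ with the following property. Let $m_0\geq8\pi$, let $\rho$ be small, and let $t_0+\rho^2<T$. If $\int_{B_{\rho/\e_0}(z_0)}|u|\leq m_0+\e_0$ on $[t_0,t_0+\rho^2]$, then $G(z_0,\rho,t_0)\leq m_0+C\rho^2$.
\end{lemma}

\begin{proof}
Assume $G(z_0,\rho,t_0)\geq m_0$. By \eqref{equi}, a mass at least $4\pi$ remains in $B_{\rho/4\e_0}(z_0)$ during the whole interval. Let $r(t)^2=t_0+\rho^2-t$, and let $g(t)$ be the maximum of $G(z,r(t),t)$ over $|z-z_0|\leq\rho/2\e_0$. While $g\geq m_0$, the hypothesis forces every maximum point to be interior and to satisfy $q+e\lesssim\e_0$. Then \eqref{G1} and \eqref{G2} give, for almost every $t$,
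\[
r^2g'\geq7(g-8\pi+q)-2q-C\e_0q-Cr^2\geq-Cr^2 .
\]
If $g(t_0)>m_0+C\rho^2$, it follows that $g>m_0$ throughout. But $g\to0$ as $r\to0$, because $u$ is bounded on this interval.
\end{proof}

\subsection{The parabolic scale}

By \eqref{equi}, $u(t)$ converges weakly as $t\to T$ to a finite measure, uniformly over the translates of a test function. Let $\mathcal S$ be the finite set of its atoms of mass at least $8\pi$. By Lemma \ref{lem:reg}, $u$ is bounded in $W^{k,1}\cap W^{k,\infty}$ outside any neighborhood of $\mathcal S$. In particular $\mathcal S\neq\emptyset$, and the limit is $\sum_{X\in\mathcal S}m_X\delta_X+u^*$ with $u^*\in L^1$. Kato's inequality gives $\frac d{dt}\int|u|(1-\chi(x/\rho))\lesssim1/\rho$ for large $\rho$. So $u(t)\to u^*$ in $L^1$ outside any neighborhood of $\mathcal S$.

\begin{lemma}[Quantization]\label{lem:quant}
Let $X\in\mathcal S$ and $r_n\to0$. Along a subsequence, $r_n^2u(X+r_nx,T+r_n^2t)$ converges weakly, for every $t<0$, to a sum of masses $8\pi$ placed at distinct points of $B_{C\sqrt{-t}}$. Their number is $m_X/8\pi$.
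\end{lemma}

\begin{proof}
By \eqref{equi} a subsequence converges for all $t\leq0$ to a weakly continuous family of measures $\mu_t\geq0$, with $\mu_0=m_X\delta_0$. Use \eqref{equi} with $\chi(x/\rho)$ and $|x|^2\chi(x/\rho)$, and let $\rho\to\infty$. This shows that $\mu_t$ has mass $m_X$ and second moment $O(|t|)$.

Let $t<0$. An atom of $\mu_t$ has mass $\bar m\geq8\pi$ by Lemma \ref{lem:reg}. If $\bar m>8\pi$, we contradict Lemma \ref{lem:vir} by taking $m_0$ slightly below $\bar m$ and a small radius. So all atoms have mass $8\pi$, and they lie in $B_{C\sqrt{-t}}$.

By Lemma \ref{lem:reg}, the complement of the atoms is relatively open in $\Rb^2\times(-\infty,0]$. There $\mu_t$ has a continuous density, which solves a linear parabolic equation with locally bounded coefficients. This density is nonnegative and vanishes at $t=0$. Every time slice of the set is connected, so the strong maximum principle shows that the density is zero.
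\end{proof}

Let $8\pi N=\sum m_X$. The set of all limits $\mu_{-1}$ is compact, so the distances between their atoms are bounded below. Hence there are $c_0>0$ and points $p_1(t),\dots,p_N(t)$, each within $C\sqrt\sigma$ of a fixed point of $\mathcal S$, such that
\begin{equation}\label{points}
|p_i-p_j|\geq4c_0\sqrt\sigma\quad(i\neq j),\qquad\int_{B_{c\sqrt\sigma}(p_j)}|u(t)|\to8\pi\quad\text{for every }c\in(0,2c_0].
\end{equation}

\subsection{The profile}

Fix $j$, take $t$ close to $T$, and define
\[
D(r,t)=8\pi+C_1r^2-\max_{|z-p_j|\leq c_0\sqrt\sigma/2}G(z,r,t).
\]
When $t$ varies by $o(\sigma)$ we keep the ball fixed in this definition. By \eqref{points}, \eqref{equi} and Lemma \ref{lem:vir}, we can choose $C_1$ and $c_1>0$ so that $D(r,t)\geq r^2$ for $r\leq2c_1\sqrt\sigma$.

Suppose that $D(r,t)\leq1$. Then any maximum point $z$ is interior. For $r\leq\rho\leq c_1\sqrt\sigma$ we have $G(z,2\rho,t)-G(z,r,t)\leq D(r,t)+C\rho^2$. With \eqref{M}, this yields
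\begin{equation}\label{D1}
\int_{B_\rho(z)}|u|\min\Big(1,\frac{|x-z|^2}{r^2}\Big)+\Big|8\pi-\int_{B_\rho(z)}u\Big|\lesssim D(r,t)+\rho^2 .
\end{equation}
Inserting the case $\rho=r$ in \eqref{G1}, we obtain
\begin{equation}\label{D2}
r|\pa_rD|+r^2|\pa_tD|\lesssim D .
\end{equation}

\begin{lemma}[Decay of the tail]\label{lem:neck}
There is $\e_1>0$ such that, if $\sigma\leq\e_1$, $r\leq\e_1\sqrt\sigma$ and $D(r,t)\leq\e_1$, then $D(2r,t)\leq\frac13D(r,t)+r^2/\e_1$.
\end{lemma}

\begin{proof}
Take counterexamples $(r_n,t_n)$ with $\e_1=1/n$, and let $D_n=D(r_n,t_n)$. By \eqref{D2}, $r_n^2=o(D_n)$. Rescale $u$ to $u_n$ so that $r_n=1$, $t_n=0$, and the origin is a maximum point at time $0$. Then $u_n^-=o(D_n)$ uniformly. By \eqref{D2}, the bound \eqref{D1} holds at every fixed $t\in\Rb$ and $\rho\geq1$, with right side $(Ce^{C|t|}+o(1))D_n$.

Let $z_n(t)$ be the center of mass of $\chi u_n(t)$. As long as $u_n$ concentrates in $B_{1/2}$, formula \eqref{weak} with $\chi$ and $\chi x$ gives $\dot z_n\to0$. Hence $z_n$ and $\dot z_n$ tend to zero locally uniformly on $\Rb$. The distance from $z_n$ to the maximum point is $O(D_n^{1/2})$. So the same bounds hold, about the origin, for $v_n(y,t)=u_n(z_n+y,t)$.

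Away from the origin $v_n\to0$, and its drift tends to $-4y/|y|^2$. Along a subsequence, for $y\neq0$ and $r>0$,
\[
D_n^{-1}v_n\to\varrho\geq0,\qquad D_n^{-1}\Big(8\pi-\int_{B_r}v_n\Big)\to w .
\]
Here $\pa_t\varrho=\As\varrho$, $\pa_rw=-2\pi r\varrho^0$ and $\pa_tw=\pa_r^2w+\frac3r\pa_rw$. Moreover $\int\varrho\min(1,|y|^2)$, and with it $\int_0^1|w|r\,dr$, is locally bounded in $t$. This makes the origin a removable singularity of $w$, seen as a solution of the heat equation in $\Rb^4$. Thus $\varrho^0$ is a nonnegative solution of the heat equation on $\Rb^6\times\Rb$. If it were positive, the Li-Yau inequality \cite{LY} would make $\ln\varrho^0$ subharmonic in $\Rb^6$. Then $\varrho^0$ would be nondecreasing in $r$, against its integrability. So $\varrho=0$ and $w$ is a constant.

Now use \eqref{weak} with $\varphi=\chi|y|^2$, and let $m=\int_{B_1}v_n$. The ball $B_1$ contributes $4m-m^2/2\pi$, and the terms involving $B_4\setminus B_1$ are $o(D_n)$. The field of the remaining mass, minus $\dot z_n$, tends to zero in $C^1(B_2)$. It contributes $o(D_n)$, because $|\int v_n\nabla\varphi|+\int_{B_2}|v_n||y|^2\lesssim D_n$. So $J=\lim D_n^{-1}\int v_n\varphi$ satisfies $J'=4w$. As $J\geq0$ on $\Rb$, we get $w=0$.

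Let $I_n=\int_{B_1}u_n(0)|x|^2$. Since $\varrho$ and $w$ vanish, the expansion $\psi=1-2|x|^2+|x|^4$ gives $D_n=2I_n+o(D_n)$ and $D(2r_n,t_n)\leq I_n/2+o(D_n)$. This contradicts $D(2r_n,t_n)>D_n/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\lambda_*(t)$ be the smallest $r$ with $D(r,t)=\e_1$, and let $z(t)$ be a corresponding maximum point. By \eqref{points}, $\lambda_*=o(\sqrt\sigma)$. Iteration of Lemma \ref{lem:neck} gives
\begin{equation}\label{tail}
D(r,t)\lesssim(\lambda_*/r)^{3/2}+r^2\qquad\text{for }\lambda_*\leq r\leq\e_1\sqrt\sigma .
\end{equation}
For a small fixed $c$, balls of radius $c\lambda_*$ near $p_j$ carry a mass at most $8\pi-\e_1/2$. Let $t_n\to T$ and $\lambda_n=\lambda_*(t_n)$. By \eqref{equi} and Lemma \ref{lem:reg}, a subsequence of $\lambda_n^2u(z(t_n)+\lambda_ny,t_n+\lambda_n^2s)$ converges locally smoothly on $\Rb^2\times[-s_0,s_0]$, with $s_0>0$ fixed. The limit $V$ is a bounded positive solution of \eqref{KS}. By \eqref{D1} and \eqref{tail}, it has mass $8\pi$ and $\int_{|y|>\rho}V(0)\lesssim\rho^{-3/2}$.

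Let $\mathcal K$ be the set of all functions $V(0)$ obtained in this way. It is compact in $C^\infty_{\rm loc}$. By the uniform bounds, the free energy
\[
\mathcal F(V)=\int V\ln V+\frac1{4\pi}\iint\ln|y-y'|\,V(y)V(y')
\]
is finite and continuous on $\mathcal K$. At mass $8\pi$ it is invariant under translations and scaling. Each $V(s)$ belongs to $\mathcal K$ up to these symmetries. Indeed $V(s)$ is bounded and has mass $8\pi$, so $\lambda_*(t_n+\lambda_n^2s)/\lambda_n$ is bounded above and below. As $V$ is bounded with finite first moment, the usual identity $\frac d{ds}\mathcal F=-\int V|\nabla(\ln V-\Phi_V)|^2$ holds. If the right side vanishes, then $V$ is some $U_{\lambda,z}$ by the theorem of Chen-Li \cite{CL}.

If $V(0)$ maximizes $\mathcal F$ on $\mathcal K$, then $\mathcal F(V(s))$ is constant for $s\leq0$. So the maximum is $\mathcal F(U)$. Using $s\geq0$, the minimum is also $\mathcal F(U)$. Therefore every limit $V$ has constant energy and is a stationary state.

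We thus find $\lambda_j(t)=o(\sqrt\sigma)$ and $x_j(t)=p_j(t)+o(\sqrt\sigma)$ such that
\begin{equation}\label{prof}
\lambda_j^2u(x_j+\lambda_jy,t)\to U\quad\text{in }C^\infty_{\rm loc}.
\end{equation}
These profiles exhaust the masses $m_X$, and with \eqref{M} the convergence in $L^1$ follows. Clearly $8\pi N\leq\int u_0^+$. If $u$ is radial, the finite set $\mathcal S$ and the measures of Lemma \ref{lem:quant} are invariant under rotations, so $N=1$.
\end{proof}

\section{Reduction to a radial equation}\label{sec3}

\subsection{Modulation and equations}

From now on $N=1$ and $t$ is close to $T$. By \eqref{prof} and the implicit function theorem, we can choose the parameters $\lambda(t)$ and $x^*(t)$ smoothly so that $v(y,t)=u(x^*(t)+y,t)$ satisfies
\begin{equation}\label{orth}
\int v\,y\,\chi(y/\lambda)=0,\qquad\int v\,\chi(y/\lambda)=\int U\chi .
\end{equation}
This changes $\lambda$ by a factor $1+o(1)$. We use the notation
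\begin{gather*}
r=|y|,\qquad d=\lambda+r,\qquad R=\sqrt{r^2+\sigma},\qquad a=\lambda^2,\qquad f=v^\perp,\qquad A=\nabla\Phi_f-\dot x^*,\\
W(r,t)=4-\frac1{2\pi}\int_{B_r}v,\qquad Q(r,t)=\int_0^rW(r',t)\,r'dr' .
\end{gather*}
For the stationary state of scale $\sqrt b$, the last two functions are
\[
W_b=\frac{4b}{b+r^2},\qquad Q_b=2b\ln\Big(1+\frac{r^2}b\Big),
\]
and we set $W_0=Q_0=0$. Since $U$ is stationary, differentiation of \eqref{orth} gives $\dot a\to0$. Theorem \ref{th1} and Lemma \ref{lem:reg} give, for all $k$,
\begin{equation}\label{close}
|W-W_a|+d^{2+k}|\nabla^k(v-U_{\lambda,0})|\to0\qquad\text{as }R\to0 .
\end{equation}
By \eqref{D1} and \eqref{tail}, for some $c>0$,
\begin{equation}\label{tailW}
|W|\lesssim(\lambda/d)^{3/2}+r^2\qquad\text{for }r\leq c\sqrt\sigma .
\end{equation}
The drift of $v$ is $(W-4)y/r^2+A$. Hence
\begin{align}
\pa_tv&=\As v-\nabla\cdot\big(v(Wy/r^2+A)\big)\qquad(y\neq0),\label{eqv}\\
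\pa_tf&=\Delta f-\big[\nabla\cdot\big(f(W-4)y/r^2+vA\big)\big]^\perp,\label{eqf}\\
\pa_tQ&=\Delta Q-\tfrac12W^2+\Sigma,\qquad\Sigma=\frac1{2\pi}\int_{B_r}f\,A\cdot y\,dy.\label{eqQ}
\end{align}
For \eqref{eqQ} we used that $W(0,t)=4$ and that $A\cdot y$ has zero angular average.

\subsection{The nonradial part}

\begin{lemma}\label{lem:nr}
For every $\e\in(0,1)$ and every $k$, we have $|\nabla^kf|\lesssim d^{-\e-k}$ and $|\nabla^kA|\lesssim d^{1-\e-k}$ for $r\leq2$. Moreover $\dot x^*$ is bounded.
\end{lemma}

\begin{proof}
Fix $t_0$ close to $T$, and let $K(t)$ be $1$ plus the supremum of $\min(d,1)^\e|f|$ over $\Rb^2\times[t_0,t]$. For $r\leq2$,
\[
|\nabla\Phi_f(y)-\nabla\Phi_f(0)|\lesssim\int\frac{|y|\,|f(y')|}{|y'|\,|y-y'|}dy'\lesssim Kd^{1-\e}.
\]
Differentiate the first condition in \eqref{orth} and use \eqref{eqf}. The coefficient of $A(0)$ is the matrix $\int v\nabla(y\chi(y/\lambda))$, which tends to a positive multiple of the identity. All other terms are $O(K\lambda^{1-\e})$. So $|A|\lesssim Kd^{1-\e}$ and $|\dot x^*|\lesssim K$. It suffices to show that $K$ is bounded. The bounds on derivatives then follow by interpolation with \eqref{close}, since $\e$ is arbitrary.

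Suppose that $d_n^\e|f(y_n,t_n)|\geq K(t_n)/2\to\infty$, with $d_n=\min(d(y_n,t_n),1)$. Then $t_n\to T$ and $d_n\to0$. The functions
\[
f_n(y,t)=K(t_n)^{-1}d_n^\e f(d_ny,t_n+d_n^2t),\qquad t\leq0,
\]
solve heat equations whose sources are divergences of locally bounded fields. This holds on $\Rb^2$ if $d_n/\lambda(t_n)$ is bounded, and away from the origin otherwise. So a subsequence converges locally uniformly to a nonzero function $g$ with $g^0=0$ and $|g|\leq r^{-\e}$.

If $d_n/\lambda(t_n)\to\infty$, then $\pa_tg=\As g$, by \eqref{close} and $\dot a\to0$. Lemma \ref{A1} gives $g=0$.

Otherwise, after a change of scale, $|g|\lesssim(1+r)^{-\e}$, $\int g\,y\chi=0$, and
\[
\pa_tg=\Delta g+\frac{4r}{1+r^2}\pa_rg+2Ug-\nabla U\cdot A_\infty .
\]
Here $|A_\infty|\lesssim(1+r)^{1-\e}$, and $A_\infty(y)-A_\infty(0)$ is the field of $g$, computed with the value of the kernel at $y=0$ subtracted. Interior estimates give $|\nabla g|\lesssim(1+r)^{-1-\e}$, so $|\pa_tg-\As g|\lesssim r^{-4-\e}$. By Lemma \ref{A1}, $|g|\lesssim(1+r)^{-2-\e}$. Then $A_\infty=\nabla\Phi_g-\omega(t)$ with $\omega$ bounded, and Lemma \ref{A2} gives $g=0$. Both cases are contradictory.
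\end{proof}

\subsection{The induction}

\begin{definition}[Reduction]\label{def:red}
Let $\beta>2$. A reduction of order $\beta$ is a function $Z(r,t)$, defined for small $R$, with $Z(0,t)=0$, of class $C^2$ in $r>0$ and $C^1$ in $t$, such that $\tW=\pa_rZ/r$ satisfies
\begin{equation}\label{red}
|\tW-W|\lesssim r^2+\sigma^{\beta-1},\qquad\big|\pa_tZ-\Delta Z+\tfrac12\tW^2\big|\lesssim r^2|\tW|+R^{2\beta-2}.
\end{equation}
We require $Z$ to be continuous up to $r=0$.
\end{definition}

\begin{proposition}[Dichotomy]\label{PA}
Let $Z$ be a reduction of order $\beta\notin\mathbb N$. Either
\begin{equation}\label{alt}
|\tW|\lesssim R^{2\beta}r^{-2},
\end{equation}
or $\lambda$ satisfies \eqref{law1}, or $\lambda$ satisfies \eqref{lawl} for an integer $2\leq\ell<\beta$.
\end{proposition}

\begin{proposition}[Improvement of the order]\label{PB}
Let $\beta>2$ and assume that
\begin{equation}\label{Ab}
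|W|\lesssim r^2+\sigma^\beta r^{-2}.
\end{equation}
Then there is a reduction of order $\beta+\frac12$.
\end{proposition}

\begin{proof}[Proof of the trichotomy in Theorem \ref{th2}]
By Lemma \ref{lem:nr}, $|\Sigma|\lesssim r^3$. So $Q$ is a reduction of order $9/4$. Assume that neither (i) nor (ii) holds, and that a reduction of order $\beta\in\frac94+\frac12\mathbb N$ exists. Then \eqref{alt} holds. Since $\sigma^{\beta-1}\leq\sigma^{\beta/2}\leq r^2+\sigma^\beta r^{-2}$, we get \eqref{Ab}, and so a reduction of order $\beta+\frac12$. By induction \eqref{Ab} holds for arbitrarily large $\beta$. At $r=\lambda$, where $W\to2$, it gives $a\lesssim\sigma^\beta$. This is (iii).
\end{proof}

\section{The blowup laws}\label{sec4}

In this section we prove Proposition \ref{PA}. By \eqref{close} and \eqref{red},
\begin{equation}\label{Zclose}
\tW=W_a+o(1),\qquad Z=Q_a+o(r^2)\qquad\text{as }R\to0 .
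\end{equation}

\subsection{A barrier across the stationary state}

\begin{lemma}\label{lem:bar}
Let $t_1<t_2<T$, and let $R_1^2=r_1^2+T-t_1$ be small. Let $0\leq b\leq r_1^2$, and assume that $a\leq r_1^2$ on $[t_1,t_2]$. Then $Y=Z-Q_b$ satisfies, for each choice of sign,
\[
\sup_{r\leq r_1}\pm Y(r,t_2)\leq\sup_{[t_1,t_2]}(\pm Y(r_1,\cdot))_++Cr_1^2(b+R_1^{2\beta-2})+4e^{-\frac{t_2-t_1}{4r_1^2}}\sup_{r\leq r_1}|Y(r,t_1)| .
\]
If $b=0$ and the sign is $+$, the positive part may be omitted.
\end{lemma}

\begin{proof}
We have $\Delta Q_b=W_b^2/2$ and $r^2W_b\leq4b$. Hence
\[
\big|\pa_tY-\Delta Y+\tfrac12(\tW^2-W_b^2)\big|\leq Cr|\pa_rY|+E,\qquad E=C(b+R_1^{2\beta-2}).
\]
By convexity, $W_b\,\pa_rY/r\leq\frac12(\tW^2-W_b^2)\leq\tW\,\pa_rY/r$. So $Y$ and $-Y$ are subsolutions, with source $E$, for the operators $\pa_t-\Delta+(W_{b'}+o(1))r^{-1}\pa_r$, with $b'=b$ and $b'=a(t)$ respectively. The function $\Psi_b=r^2+2b^2/(b+r^2)$ satisfies
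\[
\Delta\Psi_b-W_b\frac{\pa_r\Psi_b}r=4\,\frac{b^2+r^4}{(b+r^2)^2}\geq2,\qquad|\pa_r\Psi_b|\leq2r,\qquad|\pa_b\Psi_b|\leq2 .
\]
Since $\dot a\to0$, each of the two operators applied to $\Theta=4r_1^2-\Psi_{b'}$ gives at least $1$. Also $r_1^2\leq\Theta\leq4r_1^2$ for $r\leq r_1$, and $Y(0,t)=0$. We compare $\pm Y$ with a constant plus $(E+Ke^{-(t-t_1)/4r_1^2})\Theta$, where $K=r_1^{-2}\sup|Y(t_1)|$. This gives the estimate.

If $b=0$ and the sign is $+$, the drift is $O(r)$. We may then add $\e\ln r$ to $Y$ and let $\e\to0$, so the value at $r=0$ plays no role.
\end{proof}

\subsection{Proof of Proposition \ref{PA}}

We view $Z$ as a function of $(r,\sigma)$. Let $\Lambda(K)$ be the supremum of $|Z|$ on $\mathcal C(K)=\{r^2\leq K,\ 0<\sigma\leq K\}$. By \eqref{Zclose}, $\Lambda(\sigma)=o(\sigma)$. As $\tW$ is bounded, \eqref{red} is a linear inequality for $Z$ with drift $O(1/r)$. The interior gradient estimate gives
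\begin{equation}\label{grad}
r^2|\tW|\lesssim\Lambda(4R^2)+R^{2\beta}.
\end{equation}
If $\Lambda(\sigma)\lesssim\sigma^\beta$, this is \eqref{alt}. So we assume that $\Lambda/\sigma^\beta$ is unbounded. Let $\ell\geq1$ be the integer part of $\sup\{\kappa:\Lambda\lesssim\sigma^\kappa\}$. Fix $\kappa\in(\ell,\ell+1)$ with $\kappa\leq\beta$ such that $\Lambda/\sigma^\kappa$ is unbounded.

\step{1}{Compactness} Suppose that $\sigma_n\to0$ and that
\begin{equation}\label{adm}
\sigma_n^\beta=o(\Lambda(\sigma_n)),\qquad\Lambda(K\sigma_n)\lesssim K^\kappa\Lambda(\sigma_n)\quad\text{for }K\geq1 .
\end{equation}
Let $Z_n=Z(\sqrt{\sigma_n}r,\sigma_n\sigma)/\Lambda(\sigma_n)$. Away from the axis the rescaled $\tW$ tends to zero. So a subsequence of $Z_n$ converges to a solution $P$ of the heat equation, locally uniformly in $\{r>0,\ \sigma\geq0\}$. As $|P|\lesssim(1+R^2)^\kappa$, the axis is removable and $P$ is a polynomial:
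\[
P=\sum_{j\leq\ell}c_jP_j,\qquad P_j=\sigma^jL_j(r^2/4\sigma).
\]
Apply Lemma \ref{lem:bar} with $b=0$, $r_1^2=\delta\sigma_n$ and $t_2-t_1=\sqrt\delta\sigma_n$. Let $n\to\infty$ and then $\delta\to0$. We find that nothing is lost near the axis: for every $K>0$,
\begin{equation}\label{conv}
\Lambda(K\sigma_n)/\Lambda(\sigma_n)\to\sup_{\mathcal C(K)}|P| .
\end{equation}
The right side is comparable to $\max_j|c_j|K^j$, and equals $1$ for $K=1$.

\step{2}{Only $P_\ell$ appears} Call $\sigma$ a record if it maximizes $\Lambda(\sigma')/\sigma'^\kappa$ over $\sigma'\geq\sigma$. There are arbitrarily small records, and they satisfy \eqref{adm}. By \eqref{conv}, there is $\theta\in(0,1)$ such that $\Lambda(\theta\sigma)\geq2\theta^\kappa\Lambda(\sigma)$ at every small record. So $[\theta\sigma,\sigma)$ contains a new record, with at least twice the value. Since $\Lambda$ is monotone, it follows that every sequence $\sigma_n\to0$ satisfies \eqref{adm}.

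For a possibly smaller $\theta$ and all small $\sigma$, \eqref{conv} also gives the implication
\[
\Lambda(\sigma)\geq\theta^{\ell-\frac12}\Lambda(\sigma/\theta)\quad\Longrightarrow\quad\Lambda(\theta\sigma)\geq\theta^{\ell-\frac12}\Lambda(\sigma).
\]
Indeed the first inequality forces $|c_\ell|\lesssim\sqrt\theta$ in the limit, and then $\sup_{\mathcal C(\theta)}|P|\gtrsim\theta^{\ell-1}$. If it held for one small $\sigma$, we would get $\Lambda\gtrsim\sigma^{\ell-1/2}$, against the definition of $\ell$. So it fails for all small $\sigma$, and every limit is a nonzero multiple of $P_\ell$. The multiple is positive: otherwise the last assertion of Lemma \ref{lem:bar} would give $Z(0,t)<0$. Thus, for a constant $c>0$,
\begin{equation}\label{shape}
Z_n\to cP_\ell\quad\text{for every }\sigma_n\to0,\qquad\Lambda(\sigma)=\sigma^{\ell+o(1)} .
\end{equation}

\step{3}{The scale} Let $L=\ln(\sigma/a)$, which tends to infinity. We claim that
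\begin{equation}\label{scale}
2aL\sim c\Lambda(\sigma).
\end{equation}
Fix a small $\delta$, and let $t\to T$. Write $\Lambda=\Lambda(\sigma)$, and define $b=o(\sigma)$ by $2b\ln(\sigma/b)=c\Lambda$. Then $\sigma^\beta=o(b)$.

For $r_1^2=\delta\sigma$ we have $Q_b(r_1)\sim c\Lambda$. By \eqref{shape} and Lemma \ref{lem:bar}, used on intervals of length $\sqrt\delta\sigma$,
\[
|Z-Q_b|\leq C\sqrt\delta\,\Lambda\qquad\text{on }\{r\leq r_1\}\times[t-\sqrt\delta\sigma,t].
\]
Now let $r_2^2=\sqrt{\sigma b}$. On this time interval $a\lesssim\Lambda=o(r_2^2)$, by \eqref{Zclose} at $r=\lambda$. Also $Q_{(1\pm\eta)b}(r_2)\sim(1\pm\eta)c\Lambda/2$. So for $\eta=C'\sqrt\delta$ the value $Z(r_2)$ stays between $Q_{(1-\eta)b}(r_2)$ and $Q_{(1+\eta)b}(r_2)$. We apply Lemma \ref{lem:bar} again, with radius $r_2$. This time all errors are $o(b)$, and at time $t$
\[
Q_{(1-\eta)b}-o(b)\leq Z\leq Q_{(1+\eta)b}+o(b)\qquad\text{for }r\leq r_2 .
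\]
Evaluate at $r^2=b$ and use \eqref{Zclose}. Since $Q_a(\sqrt b)/b$ is a strictly increasing function of $a/b$, we obtain $|a/b-1|\leq\eta+o(1)$. As $\delta$ is arbitrary, \eqref{scale} follows. In particular $L\lesssim\tau$.

We also obtain
\begin{equation}\label{tWb}
|\tW|\lesssim(\lambda/d)^{3/2}\quad\text{for }r^2\leq\sigma,\qquad r^2|\tW|\lesssim aL\,(1+r^2/\sigma)^\beta\quad\text{for all small }r.
\end{equation}
The second bound comes from \eqref{grad} and \eqref{adm}. It implies the first for $r\geq\lambda L^2$. For $r\leq\lambda L^2$ we use \eqref{tailW} and \eqref{red}.

\step{4}{Two averages} Let $s=r^2/4\sigma$ and $\Ls=s\pa_s^2+(1-s)\pa_s+\ell$. Then $\Ls L_\ell=0$ and $\Ls(L_\ell\ln s)=2L_\ell'-L_\ell$. As $L_\ell'$ has degree $\ell-1$, there is a unique polynomial $p$ such that $\hat L=p-L_\ell\ln s$ satisfies
\[
\Ls\hat L=L_\ell,\qquad\int_0^\infty\hat L\,L_\ell\,e^{-s}ds=0 .
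\]
For $\ell=1$ we have $L_1=1-s$ and $\int_0^\infty(1-s)^2e^{-s}\ln s\,ds=1-\gamma$. So in that case
\begin{equation}\label{p0}
p=-2+(1-\gamma)(1-s),\qquad p(0)=-1-\gamma .
\end{equation}
Let $\chi_0$ be a cut-off at a fixed small radius, and put
\[
I_g=\sigma^{-\ell}\int_0^\infty\chi_0Z\,g(s)e^{-s}ds,\qquad h=I_{L_\ell},\qquad\hat h=I_{\hat L}.
\]
By \eqref{shape}, \eqref{scale} and dominated convergence,
\begin{equation}\label{h0}
h\sim2aL\sigma^{-\ell},\qquad\hat h=o(h).
\end{equation}
Primes now denote derivatives in $\tau$. We integrate by parts in \eqref{red}. There is no term at $r=0$, because $Z=O(r^2)$ and $\pa_rZ=O(r)$. With \eqref{tWb} we find, for $g=L_\ell$ and $g=\hat L$,
\[
I_g'=I_{\Ls g}-\frac1{4\sigma^\ell}\int_0^{\sqrt\sigma}\tW^2g\,e^{-s}\,r\,dr+O\Big(\frac{\sigma aL+\sigma^\beta+a^2L^2/\sigma}{\sigma^\ell}\Big).
\]
The error is $o(a\sigma^{-\ell}/L)$. We have $\int_0^\infty W_a^2\,r\,dr=8a$ and $\int_0^\infty W_a^2\ln(r^2/a)\,r\,dr=0$. With $\Gamma=L+\ln4+p(0)$,
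\[
\hat L-\Gamma L_\ell=-L_\ell\ln(r^2/a)+p-p(0)L_\ell .
\]
So \eqref{Zclose}, \eqref{tWb} and dominated convergence in the variable $r/\lambda$ give
\[
h'\sim-2a\sigma^{-\ell},\qquad\hat h'=h+(\Gamma+o(1))h' .
\]
In terms of $H=\ln(2/h)$, and by \eqref{h0}, this reads
\begin{equation}\label{ODE}
LH'\to1,\qquad1=\big(L+\ln4+p(0)+o(1)\big)H'+(\hat h/h)' .
\end{equation}

\step{5}{Integration} Let $\ell=1$. Then \eqref{h0} gives $L=H+\ln H+o(1)$. We integrate \eqref{ODE} and use \eqref{p0}:
\[
\tau=\tfrac12H^2+H\ln H+(\ln4-2-\gamma+o(1))H .
\]
Hence $\sqrt{2\tau}=L+\ln4-2-\gamma+o(1)$. That is, $a\sim4e^{-2-\gamma}\sigma e^{-\sqrt{2\tau}}$, which is \eqref{law1}.

Let $\ell\geq2$. Then $L\sim(\ell-1)\tau$, so $H'=O(1/\tau)$ and $H=O(\ln\tau)$. By \eqref{h0}, $L=(\ell-1)\tau+O(\ln\tau)$. Now \eqref{ODE} gives
\[
\frac1\tau=(\ell-1)H'+\Big(\frac{\hat h}{\tau h}\Big)'+O\Big(\frac{\ln\tau}{\tau^2}\Big).
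\]
So $(\ell-1)H-\ln\tau$ converges, and $h\sim C\tau^{-1/(\ell-1)}$ with $C>0$. By \eqref{h0}, $a\sim C'\sigma^\ell\tau^{-\ell/(\ell-1)}$, which is \eqref{lawl}.\qed

\section{Regularity in time}\label{sec5}

In this section we assume \eqref{Ab} and prove Proposition \ref{PB}. Time runs over an interval $[t_0,T)$, which we shorten finitely many times.

\subsection{Taylor classes}

Let $X_p$ be the space of smooth functions on $0<r\leq2$ with $|\nabla^kg|\lesssim r^{-p-k}$ for all $k$. Let $Y=\bigcap_kW^{k,1}(\{r>1\})$. If $X$ is one of these spaces, or $\Rb^2$, and $\kappa\geq0$, we write $g\in\Tc^\kappa(X)$ when
\[
g=\sum_{0\leq j<\kappa}g_j\sigma^j+O_X(\sigma^\kappa),\qquad g_j\in X .
\]
The bound is understood in each seminorm, and $\Tc^0$ means bounded. We need two elementary facts.

\smallskip
\noindent(T1) Let $\kappa\notin\mathbb N$. Suppose that for every small $h$ there is a polynomial $P_h$ of bounded degree with $|g-P_h|\lesssim h^\kappa$ for $\sigma\leq h$. Then $g\in\Tc^\kappa$. Indeed the $j$-th coefficients of $P_h$ and $P_{2h}$ differ by $O(h^{\kappa-j})$, and one sums over dyadic $h$.

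\smallskip
\noindent(T2) Let $w\geq0$, $g\in\Tc^0(X_p)\cap\Tc^\kappa(X_{p+w})$ and $g'\in\Tc^0(X_{p'})\cap\Tc^\kappa(X_{p'+w})$. Then $g_j\in X_{p+wj/\kappa}$ and $gg'\in\Tc^\kappa(X_{p+p'+w})$. Indeed, at radius $r$ the polynomial part of $g$ is $O(r^{-p})$ for $\sigma\lesssim r^{w/\kappa}$, which bounds its coefficients. In this range one multiplies the expansions. For larger $\sigma$, the product $gg'$ and each term of degree less than $\kappa$ are $O(\sigma^\kappa r^{-p-p'-w})$. Derivatives are treated in the same way.

\subsection{Expansion of the solution}

\begin{lemma}\label{lem:exp}
Let $\delta>0$ be small. For $0\leq\kappa\leq(1-5\delta)\beta$,
\begin{equation}\label{Bk}
x^*\in\Tc^\kappa(\Rb^2),\qquad v\in\Tc^\kappa(Y),\qquad v^0\in\Tc^\kappa(X_{4-4\delta}),\qquad f\in\Tc^\kappa(X_{3-\delta}).
\end{equation}
\end{lemma}

\begin{proof}
For $\kappa=0$ this is known. We assume \eqref{Bk} for some $\kappa\leq(1-5\delta)\beta$ and prove it for $\kappa'=\kappa+\delta/20$. Fix $0<\e\leq\delta/4$.

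The mass is conserved, so $2\pi W$ is a constant plus $\int_{|y|>r}v$. As $f^0=0$, the part of $f$ inside $B_{r/2}$ creates at radius $r$ a field bounded by $Cr^{-2}\int_{B_{r/2}}|y||f|$. This integral converges on $X_{3-\delta}$. Hence \eqref{Bk} implies
\begin{equation}\label{fields}
W\in\Tc^\kappa(X_{2-4\delta}),\qquad\nabla\Phi_f\in\Tc^\kappa(X_{2-\delta}),
\end{equation}
and $\nabla\Phi_v$ has an expansion of order $\kappa$ in each $W^{k,\infty}(\{r>1\})$. We write $x^*=\bar x+\xi$, where $\bar x$ is the polynomial part.

\step{1}{The center} Let $h$ be small, $\rho=h^{1/10}$ and $\varphi=y\chi(y/\rho)$. Since $\int v\nabla\Phi_v=0$,
\[
\frac d{dt}\int f\varphi=B-J\dot x^*,\qquad B=\int v\Delta\varphi+\int v(\nabla\varphi-I)\nabla\Phi_v,\qquad J=\int v\nabla\varphi .
\]
The quantities $B$ and $J-I\int v$ only involve the region $r\geq\rho$. By \eqref{Bk} and \eqref{fields} they are polynomials in $\sigma$ up to $O(\rho^{-5}\sigma^\kappa)$. Also $|\dot J|\lesssim\rho^{-2}$ by \eqref{equi}. Now
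\[
\frac d{dt}\Big(\int f\varphi+J\xi\Big)=B-J\dot{\bar x}+\dot J\xi ,
\]
so $\int f\varphi+J\xi$ is a polynomial up to $O(\rho^{-5}\sigma^{\kappa+1})$. By \eqref{Bk}, $\int f\varphi$ is a polynomial up to $O(\rho^\delta\sigma^\kappa)$. For $\sigma\leq h$, \eqref{Ab} and Lemma \ref{lem:nr} give $J=8\pi I+O(\rho)$. So for $\sigma\leq h$ the function $\xi$ is a polynomial up to $O(h^{\kappa+\delta/10})$. By (T1), $x^*\in\Tc^{\kappa'}$. We redefine $\bar x$ so that $\xi=O(\sigma^{\kappa'})$.

\step{2}{The exterior zone} On $r>1$,
\[
\pa_t(v-\xi\cdot\nabla v)=\Delta v-\nabla\cdot\big(v(\nabla\Phi_v-\dot{\bar x})\big)-\xi\cdot\nabla\pa_tv\in\Tc^\kappa(Y).
\]
Integration gives $v\in\Tc^{\kappa'}(Y)$.

\step{3}{Removing the core} Let $\mu=\min(1,\sigma^\beta r^{-2})$ and $\zeta=\chi(r^4/\sigma^\beta)$. Interpolation between \eqref{Ab} and \eqref{close} gives $|\pa_r^kW|\lesssim(r^2+\mu)r^{-k-\e}$. Recall that $v^0=-\pa_rW/r$ and $a\lesssim\sigma^\beta$. On the support of $\zeta$ we have $r^2\lesssim\mu$. With Lemma \ref{lem:nr} we get there
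\[
|W|+r^2|v|\lesssim\mu r^{-\e},\qquad|vA|+|fW|/r\lesssim\mu r^{-1-2\e},\qquad|v^0W|/r\lesssim\mu^2r^{-3-2\e},
\]
and each derivative costs a factor $1/r$. Note that $\mu\leq\sigma^\kappa r^{-2+10\delta}$.

On the support of $1-\zeta$ we have $\mu\lesssim r^2$. Put
\[
\hat v=(1-\zeta)v,\qquad\hat V=(1-\zeta)Wy/r^2+\nabla\Phi_f-\dot{\bar x}.
\]
Then $\hat v\in\Tc^0(X_\e)$ and $\hat V\in\Tc^0(X_0)$. By \eqref{Bk}, \eqref{fields} and the bounds above, both belong to $\Tc^\kappa(X_{4-4\delta})$. By (T2), $\hat v\hat V\in\Tc^\kappa(X_{4-4\delta+\e})$. Moreover $\pa_t\hat v\in\Tc^0(X_{2+\e})$, by \eqref{eqv} and because $|\pa_t\zeta|\lesssim r^{-2}$ for $\beta\geq2$.

\step{4}{The interior zone} The flux in \eqref{eqv} equals
\[
\hat v\hat V-\hat v\dot\xi+\zeta vA+\zeta(2-\zeta)vWy/r^2 .
\]
We remove $\dot\xi$ by setting $g=v-\xi\cdot\nabla\hat v$. Then
\[
\pa_tg-\As g=-\nabla\cdot\big(\hat v\hat V+\zeta vA+\zeta(2-\zeta)vWy/r^2\big)-\xi\cdot\nabla\pa_t\hat v+\As(\xi\cdot\nabla\hat v).
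\]
The term $\nabla\cdot(\zeta(2-\zeta)v^0Wy/r^2)$ is radial, and it is $O(\sigma^\kappa)$ in $X_{6-9\delta}$. By Step 3, the rest of the right side belongs to $\Tc^\kappa(X_{5-3\delta})$. Multiplying $g$ by $\chi$ creates terms of class $\Tc^\kappa$ supported in $1\leq r\leq2$.

We apply Lemma \ref{A3} to $\chi g^0$ with $(p,q)=(4-4\delta,6-9\delta)$, and to $\chi g^\perp$ with $(p,q)=(3-\delta,5-3\delta)$. In both cases the gain $\eta$ of that lemma is at least $\delta$. As $\xi\cdot\nabla\hat v=O(\sigma^{\kappa'})$ in $X_{1+\e}$, this and Step 2 give \eqref{Bk} for $\kappa'$.
\end{proof}

\subsection{Proof of Proposition \ref{PB}}

Apply Lemma \ref{lem:exp} with $\kappa=\beta-\frac12>1$, and write $x^*=\bar x+\xi$ with $\xi=O(\sigma^\kappa)$. The source in \eqref{eqQ} is
\[
\Sigma=\hat\Sigma-\dot\xi\cdot\Pi,\qquad\hat\Sigma=\frac1{2\pi}\int_{B_r}f(\nabla\Phi_f-\dot{\bar x})\cdot y,\qquad\Pi=\frac1{2\pi}\int_{B_r}fy .
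\]
By Lemma \ref{lem:nr} and (T2), $f(\nabla\Phi_f-\dot{\bar x})\in\Tc^0(X_{\delta/2})\cap\Tc^\kappa(X_{3-\delta/2})$. So $\hat\Sigma\in\Tc^0(X_{-2})\cap\Tc^\kappa(X_0)$, and by (T2) again
\[
\hat\Sigma=\sum_{j<\kappa}\Sigma_j(r)\sigma^j+O(\sigma^\kappa),\qquad|\Sigma_j|\lesssim r^{2-2j/\kappa}.
\]
We look for a corrector $\bar Q=\sum_{j<\kappa}q_j(r)\sigma^j$, with $q_j=\int_0^rw_j\,r'dr'$ and $q_j=0$ for $j\geq\kappa$, by solving
\[
w_j(r)=\frac1{r^2}\int_0^r\Big(\frac12\sum_{i\leq j}w_iw_{j-i}-\Sigma_j-(j+1)q_{j+1}\Big)r'dr',\qquad j<\kappa .
\]
Since $\kappa>1$, this is a contraction on a short interval $[0,r_0]$, in the set $|w_j|\leq Cr^{2-2j/\kappa}$. By Young's inequality, $\bar W=\pa_r\bar Q/r$ satisfies
\[
|\bar W|\lesssim r^2+\sigma^\kappa,\qquad\pa_t\bar Q=\Delta\bar Q-\tfrac12\bar W^2+\hat\Sigma+O(\sigma^\kappa).
\]
By Lemma \ref{lem:nr} and \eqref{eqf}, the functions $\pa_t\Pi$, $\Delta\Pi$ and $\pa_r\Pi/r$ are bounded. So $Z=Q-\bar Q+\xi\cdot\Pi$ satisfies $\tW=W-\bar W+O(\sigma^\kappa)$ and
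\[
\pa_tZ-\Delta Z=-\tfrac12(W^2-\bar W^2)+O(\sigma^\kappa)=-\tfrac12\tW^2-\bar W\tW+O(\sigma^\kappa).
\]
As $\tW$ is bounded, $Z$ is a reduction of order $\kappa+1=\beta+\frac12$.\qed

\section{Radial data and nonnegative data}\label{sec6}

We prove the last two assertions of Theorem \ref{th2}.

\medskip
\noindent\textbf{Radial data.} Here $x^*=0$ and $f=0$, so $Q$ is a reduction of every order, and
\begin{equation}\label{eqW}
\pa_tW=\pa_r^2W+\frac{3-W}r\pa_rW,\qquad W(0,t)=4 .
\end{equation}
Suppose that (iii) holds. By Proposition \ref{PA}, $r^2W=O(R^k)$ for every $k$. We contradict this by counting intersections with a regular solution.

\step{1}{Regular solutions with many zeros} Let $n\geq1$ and $z=r^2$. We seek a solution of the equation in \eqref{eqW} of the form $W^*=\e\sigma^n+\int_0^zg$. The equation becomes
\[
g=\mathcal I(2W^*g-\pa_\sigma W^*),\qquad\mathcal I(\sigma^jz^k)=\frac{\sigma^jz^k}{4(k+2)} .
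\]
The power series $\sum c_{jk}\sigma^jz^k$ with finite norm $\sum|c_{jk}|\binom{j+k}k^{-1}$ form a Banach algebra, and they converge for $|\sigma|+|z|\leq1$. On this algebra $\mathcal I$ and $\int_0^z$ are bounded, and $\mathcal I\pa_\sigma\int_0^z$ has norm at most $1/12$. So for small $\e$ there is a solution of norm $O(\e)$.

Its part of lowest degree solves the heat equation in $\Rb^4$. It is therefore a nonzero multiple of $\sigma^nL_n^{(1)}(r^2/4\sigma)$, where the generalized Laguerre polynomial $L_n^{(1)}$ has $n$ simple positive zeros. Hence, for $t$ close to $T$, the difference $W-W^*$ changes sign at least $n$ times, at radii comparable to $\sqrt\sigma$.

\step{2}{Counting} On $r>0$ the solution $W$ is smooth up to $t=T$, and analytic in $r$ \cite{Fri}. Suppose $W(\cdot,T)\equiv0$. Backward uniqueness for bounded solutions of $|\pa_tW-\Delta_{\Rb^4}W|\leq C|\nabla W|$ outside a ball \cite{ESS} gives $W=0$ for $r>1$ at earlier times. By analyticity, this contradicts $W(0,t)=4$.

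So there are $r_0<1/2$ and $t_0>T-1/4$ with $W(r_0,t)\neq0$ on $[t_0,T]$. We use Angenent's theorem \cite{Ang}. For a solution of a linear parabolic equation on an interval, with no zeros at the ends, it states that the number of zeros is finite, is nonincreasing in time, and drops at each multiple zero. We may therefore assume that $W(\cdot,t_0)$ has $n_0$ zeros in $(0,r_0)$, all simple.

Take $n>n_0$, and then $\e$ small. The difference $W-W^*$ solves a linear equation for $r>0$. It has $n_0$ zeros at time $t_0$ and does not vanish at $r=r_0$. It is positive near $r=0$ on compact subintervals of $[t_0,T)$. So it never has more than $n_0$ zeros, which contradicts Step 1.

\medskip
\noindent\textbf{Nonnegative data.} By the strong maximum principle, $u$ has a positive lower bound up to time $T$ on a circle around the blowup point. Since $u$ is a supersolution of a drift-diffusion equation, it has one inside the circle as well. So $W(r/2)-W(r)\gtrsim r^2$ for small $r$.

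Apply Proposition \ref{PA} to $Z=Q$ with $\beta=9/4$. The bound \eqref{alt} fails for $r^2$ comparable to $\sigma$. The case $\ell=2$ is excluded by \eqref{shape}, because $Q$ is concave in $r^2$ while $P_2$ is strictly convex in $r^2$. Hence \eqref{law1} holds. This completes the proof of Theorem \ref{th2}.\qed

\appendix
\section{Some useful estimates}

For $0<p<4$ we have $\As r^{-p}=-p(4-p)r^{-p-2}$. For $0<p\leq3$, the function $(r^2+t)^{-p/2}$ is a supersolution of $\pa_t-\As$.

\begin{lemma}\label{A1}
Let $0<\e<1$ and $K\geq0$. Assume that $|g|\lesssim r^{-\e}$ and $|\pa_tg-\As g|\leq Kr^{-4-\e}$ on $(\Rb^2\setminus\{0\})\times(-\infty,0]$. Then $|g|\leq Kr^{-2-\e}$.
\end{lemma}

\begin{proof}
For $t\geq t_0$ the maximum principle gives
\[
|g|\leq Kr^{-2-\e}+\delta r^{-1}+C_\delta(1+r^2+t-t_0)^{-\e/4},
\]
with $C_\delta$ independent of $t_0$. Let $t_0\to-\infty$, and then $\delta\to0$.
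\end{proof}

Let $\Ms g=g/U-\Phi_g$, where $\Phi_g=-\frac1{2\pi}\ln|\cdot|*g$. We recall from \cite{RS} and \cite[Lemma 2.3]{CGMN} that $\Ms\pa_iU=0$. Moreover, if $g^0=0$ and $\int g^2/U<\infty$, then $\int g\Ms g\geq0$, with equality only on the span of $\pa_1U$ and $\pa_2U$.

\begin{lemma}\label{A2}
Let $0<\e<1$ and let $\omega(t)$ be bounded. Let $g$ solve $\pa_tg=\nabla\cdot(U\nabla\Ms g)+\omega\cdot\nabla U$ on $\Rb^2\times(-\infty,0]$. If $|g|\lesssim(1+r)^{-2-\e}$, $g^0=0$ and $\int g\,y\chi=0$, then $g=0$.
\end{lemma}

\begin{proof}
Interior estimates give $|\nabla^kg|\lesssim(1+r)^{-2-\e-k}$, which justifies the integrations by parts below. Let $\phi=\Ms g$ and $G=\nabla\cdot(U\nabla\phi)$, so that $\pa_t\phi=\Ms G$. The quantities $E_1=\int U|\nabla\phi|^2$ and $E_2=\int G\Ms G\geq0$ are bounded, and
\[
\dot E_1=-2E_2,\qquad\dot E_2=-2\int U|\nabla\Ms G|^2 .
\]
So $E_2$ is nonincreasing and integrable on $(-\infty,0]$, hence zero. Thus $G=b\cdot\nabla U$ for some $b(t)\in\Rb^2$. Multiplying $\nabla\cdot(U\nabla(\phi-b\cdot y))=0$ by $\phi-b\cdot y$ shows that $\phi=b\cdot y$. Since $\int\phi\,\pa_iU=\int g\Ms\pa_iU=0$, we have $b=0$. Then $g=U\Phi_g$ satisfies $\int g^2/U<\infty$, so it lies in the span of $\pa_1U$ and $\pa_2U$. The orthogonality condition gives $g=0$.
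\end{proof}

\begin{lemma}\label{A3}
Let $0\leq p\leq q<6$, with $\eta=1-(q-p)/2>0$. Let $g\in\Tc^0(X_3)$ extend smoothly by zero to $r\geq2$, and let $F=\pa_tg-\As g\in\Tc^\kappa(X_q)$. Then, on a shorter interval, $g\in\Tc^{\kappa'}(X_p)$ for every $\kappa'<\kappa+\eta$.
\end{lemma}

\begin{proof}
Let $S(t)$ be the Markov semigroup of the form $\int|\nabla g|^2r^4dy$ on $L^2(r^4dy)$. Its generator is $\As$, and on radial functions it is the heat semigroup of $\Rb^6$. Let $F_0\in X_q$ extend smoothly by zero. By positivity, $|S(t)F_0|\lesssim(r^2+t)^{-q/2}$. Each spatial derivative costs a factor $1/r$, by the local estimates at scale $r$; we use the interior ones if $r^2\leq t$, and the ones up to $t=0$ otherwise. By scaling,
\[
2t\pa_tS(t)F_0=S(t)(r\pa_rF_0)-r\pa_rS(t)F_0 .
\]
It follows that $\pa_t^jS(t)=O(t^{\eta-1-j})$ as a map from $X_q$ to $X_p$, for all $j$.

Duhamel's formula holds for $g$, since the barrier $r^{-7/2}$ gives uniqueness among solutions that are $O(r^{-3})$. Equivalently, cutting off $g$ at radius $\rho$ creates an error $O(\rho)$ in $L^1(r^4dy)$. The initial datum and the polynomial part of $F$ contribute functions that are smooth in time near $T$.

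Let $\tilde F$ be the remainder of $F$, as a function of $\sigma$. It contributes $\int_\sigma^{\sigma_0}S(s-\sigma)\tilde F(s)ds$. The part $s\leq2\sigma$ is $O(\sigma^{\kappa+\eta})$. For $s\geq2\sigma$, expand $S(s-\sigma)$ in powers $\sigma^j$ with $j<n=\lceil\kappa'\rceil$. The coefficients have integrands $O(s^{\kappa+\eta-1-j})$, so their integrals extend to $s=0$ at a cost $O(\sigma^{\kappa+\eta})$. The remainder is bounded by $\sigma^n\int_{2\sigma}^{\sigma_0}s^{\kappa+\eta-1-n}ds\lesssim\sigma^{\kappa'}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ang} S. Angenent, The zero set of a solution of a parabolic equation. \textit{J. Reine Angew. Math.} \textbf{390} (1988), 79--96.

\bibitem{BKZ} P. Biler, G. Karch and J. Zienkiewicz, Optimal criteria for blowup of radial and $N$-symmetric solutions of chemotaxis systems. \textit{Nonlinearity} \textbf{28} (2015), 4369--4387.

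\bibitem{BDP} A. Blanchet, J. Dolbeault and B. Perthame, Two-dimensional Keller-Segel model: optimal critical mass and qualitative properties of the solutions. \textit{Electron. J. Differential Equations} (2006), no. 44.

\bibitem{BC1} F. Buseghin and C. Collot, Determination of the long-time dynamics for the 2D Keller-Segel equation at critical mass. arXiv:2606.20866.

\bibitem{BC2} F. Buseghin and C. Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller-Segel system. arXiv:2606.20870.

\bibitem{BDPM} F. Buseghin, J. D\'avila, M. del Pino and M. Musso, Existence of finite time blow-up in Keller-Segel system. arXiv:2312.01475.

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, Local properties of solutions of elliptic partial differential equations. \textit{Studia Math.} \textbf{20} (1961), 171--225.

\bibitem{CLW} H. Chen, J.-M. Li and K. Wang, Blow up analysis for Keller-Segel system. arXiv:2210.12299.

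\bibitem{CL} W. Chen and C. Li, Classification of solutions of some nonlinear elliptic equations. \textit{Duke Math. J.} \textbf{63} (1991), 615--622.

\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller-Segel system. \textit{Comm. Pure Appl. Math.} \textbf{75} (2022), 1419--1516; arXiv:1912.00721.

\bibitem{CGMN2} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen, Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller-Segel system. arXiv:2409.05363.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, Backward uniqueness for parabolic equations. \textit{Arch. Ration. Mech. Anal.} \textbf{169} (2003), 147--157.

\bibitem{Fri} A. Friedman, On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations. \textit{J. Math. Mech.} \textbf{7} (1958), 43--59.

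\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez, Singularity patterns in a chemotaxis model. \textit{Math. Ann.} \textbf{306} (1996), 583--623.

\bibitem{KS} E. F. Keller and L. A. Segel, Initiation of slime mold aggregation viewed as an instability. \textit{J. Theoret. Biol.} \textbf{26} (1970), 399--415.

\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator. \textit{Acta Math.} \textbf{156} (1986), 153--201.

\bibitem{Miz07} N. Mizoguchi, Rate of type II blowup for a semilinear heat equation. \textit{Math. Ann.} \textbf{339} (2007), 839--877.

\bibitem{Miz} N. Mizoguchi, Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system. \textit{Comm. Pure Appl. Math.} \textbf{75} (2022), 1870--1886.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I. \textit{Duke Math. J.} \textbf{139} (2007), 555--579.

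\bibitem{RS} P. Rapha\"el and R. Schweyer, On the stability of critical chemotactic aggregation. \textit{Math. Ann.} \textbf{359} (2014), 267--377.

\bibitem{Sim1} L. Simon, Isolated singularities of extrema of geometric variational problems. In \textit{Harmonic Mappings and Minimal Immersions}, Lecture Notes in Math. 1161, Springer, 1985, 206--277.

\bibitem{Sim2} L. Simon, Schauder estimates by scaling. \textit{Calc. Var. Partial Differential Equations} \textbf{5} (1997), 391--407.

\bibitem{Suz} T. Suzuki, \textit{Free Energy and Self-Interacting Particles}. Birkh\"auser, Boston, 2005.

\bibitem{Vel} J. J. L. Vel\'azquez, Singular solutions of partial differential equations modelling chemotactic aggregation. In \textit{International Congress of Mathematicians}, Vol. III, Eur. Math. Soc., 2006, 321--338.

\bibitem{Wei} D. Wei, Global well-posedness and blow-up for the 2-D Patlak-Keller-Segel equation. \textit{J. Funct. Anal.} \textbf{274} (2018), 388--401.

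\end{thebibliography}

\end{document}
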